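\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{On Waring's problem: eleven biquadrates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that every large integer congruent to one of $1,\dots,11$ modulo $16$ is the sum of eleven biquadrates. More generally, diagonal quartic equations in eleven variables satisfy the local-global principle.
\end{abstract}
\maketitle

\section{Introduction}

Davenport \cite{Dav} showed in 1939 that sixteen biquadrates suffice to represent all large integers. The number sixteen is forced by the prime $2$, since a biquadrate is congruent to $0$ or $1$ modulo $16$. The substance of the problem therefore lies in $G^{\#}(4)$, the least $s$ such that every large integer congruent to one of $1,\dots,s$ modulo $16$ is a sum of $s$ biquadrates. Davenport obtained $G^{\#}(4)\le14$. Vaughan lowered this bound to $13$ in \cite{V86}, and to $12$ in his memoir \cite{V89} of 1989. Kawada and Wooley \cite{KW} later reached eleven summands in the classes $1,\dots,10$ by means of the identity
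\[
x^4+y^4+(x+y)^4=2(x^2+xy+y^2)^2 .
\]
One of $x$, $y$ and $x+y$ is even, so the class $11$ escapes their argument. Nor does the identity apply to a diagonal form with general coefficients.

The present work starts from the papers of Br\"udern and Wooley \cite{BW10} and Lee \cite{Lee} on minicubes. There, mean values of Weyl sums over integers with convenient prime factors are used to dispense with a fraction of a summand. Behind such results is the question of how few summands are really needed. We do not improve Lee's exponent for cubes. We show instead that for biquadrates a whole summand can be removed.

\begin{thm}\label{thm:waring}
Every sufficiently large integer $n$ with $n\equiv r\pmod{16}$ for some $1\le r\le 11$ is the sum of eleven fourth powers of natural numbers. Thus $G^{\#}(4)\le 11$.
\end{thm}

No polynomial identity of the above kind is involved, and the coefficients may be arbitrary. Given non-zero integers $c_1,\dots,c_{11}$, call an integer $n$ \emph{admissible} if for each prime $\varpi$ the equation
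\begin{equation}\label{eq:main}
c_1x_1^4+\dots+c_{11}x_{11}^4=n
\end{equation}
has a solution in $\varpi$-adic integers, not all divisible by $\varpi$.

\begin{thm}\label{thm:diag}
Let $n$ be admissible. Suppose either that the $c_i$ are not all of one sign, or that they are all positive and $n$ is large in terms of them. Then \eqref{eq:main} is soluble in natural numbers. In particular, diagonal quartic forms in eleven variables satisfy the Hasse principle.
\end{thm}

The mean values of \cite{V89} give such a conclusion with twelve variables. Theorem \ref{thm:waring} is the case $c_1=\dots=c_{11}=1$. Indeed, the integers in question are $2$-adically admissible because every $2$-adic integer congruent to $1$ modulo $16$ is a fourth power. For odd $\varpi$, the Cauchy--Davenport theorem shows that $n-1$ is a sum of four biquadrates modulo $\varpi$, and Hensel's lemma applies.

The proof rests on eighth and tenth moment estimates for quartic Weyl sums over suitable smooth numbers, with exponents $4.525$ and $6.1505$. These may be compared with the exponents $4.594\ldots$ and $6.213\ldots$ of Br\"udern and Wooley \cite{BW00}. Our framework is the iterative method of Vaughan \cite{V89}, with fractional moments as in Wooley \cite{W95}. From Chow and Dietmann \cite{CD} we take three devices: the use of products of primes from disjoint intervals, the treatment of common factors, and the idea of letting the number of primes removed depend on the size of the Weyl sum. The unrestricted cofactor that simplifies our major arcs appears in Davidson \cite{Dvd}. Those two papers bound large values through Gram matrices, which is effective for higher degrees. Here we combine the adaptive choice with the second and fourth moments of Vaughan's differenced sum. We also sharpen the pointwise estimate for that sum, so that a factor $P^{9/50}$ may be extracted where the earlier tenth moment bounds extract $P^{2/11}$. Our argument needs both improvements.

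In section 2 we set up the Hardy--Littlewood method, and in section 3 we bound the contribution of the major arcs from below. Section 4 concerns the differenced sum, and section 5 contains the mean value estimates. The minor arcs are treated in section 6, in four ranges, and this completes the proof.

We write $e(z)=e^{2\pi iz}$, and $\|z\|$ for the distance from $z$ to the nearest integer. A statement involving $\eps$ is asserted for every $\eps>0$. Implicit constants may depend on $\eps$, on the $c_i$, and on a large integer $J$ fixed below. The letter $C$ denotes a constant that is \emph{independent of $J$}, not always the same one. Terminating decimals are exact.

\section{Existence of representations}\label{sec:setup}

If the $c_i$ are positive, put $P=(2n)^{1/4}$. Otherwise, relabel so that $c_1>0>c_2$, and let $P$ be large in terms of $n$. Let $J$ be a sufficiently large multiple of $50$, and put
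\begin{equation}\label{eq:param}
X=P^{1/J},\quad M=P^{9/50},\quad Q=P/M,\quad H=P/M^4,\quad L=X^{1/10}.
\end{equation}
Split $(X/2,X]$ into $J$ intervals of equal length, and let $\mathcal P_i$ be the set of primes in the $i$th. For $I\subseteq\{1,\dots,J\}$, let $\mathcal A_I$ be the set of products $\prod_{i\in I}\varpi_i$ with $\varpi_i\in\mathcal P_i$. Define
\[
h_I(\alpha)=\sum_{d\in\mathcal A_I}\ \sum_{1\le t\le X/2}e(\alpha d^4t^4),\qquad Z_I=X^{|I|+1}.
\]
The integers $dt$ are distinct, and are at most $Z_I$. Whenever $T\subseteq I$, we have
\begin{equation}\label{eq:factor}
h_I(\alpha)=\sum_{m\in\mathcal A_T}h_{I\setminus T}(m^4\alpha).
\end{equation}
Fix a set $I_0$ with $Z_{I_0}=Q$, and write $h=h_{I_0}$.

The image of Lebesgue measure on $[0,P]^2$ under $c_1x_1^4+c_2x_2^4$ has a density $\omega(u)$. In both of our cases there is a number $\eta>0$, depending only on the $c_i$, such that
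\begin{equation}\label{eq:density}
\omega(u)\gg P^{-2}\qquad(|u-n|\le\eta P^4).
\end{equation}
Fix $\kappa\in(0,1/2)$ with $(2\kappa)^4\sum|c_i|<\eta/2$. Let $\mathcal M_0$ be the set of primes $p\in(\kappa M,2\kappa M]$ with $p\equiv-1\pmod{8|c_1c_2|}$, omitting the divisors of $n$ when $n\ne0$. Then $|\mathcal M_0|\gg M/\log P$.

For $p\in\mathcal M_0$, let $\varrho_p$ be the number of pairs of reduced residues with
\begin{equation}\label{eq:cong}
c_1x_1^4+c_2x_2^4\equiv n\pmod{p^4}.
\end{equation}
Since $p\equiv3\pmod4$, squares and biquadrates have the same distribution modulo $p$. The congruence modulo $p$ therefore has $p+O(1)$ reduced solutions when $n\neq0$. When $n=0$ it has $2(p-1)$, because $-c_1c_2$ is then a quadratic residue. By Hensel's lemma, $\varrho_p\asymp p^4$.

Put
\[
G_p(\alpha)=\sum_{x_1,x_2}e\big(\alpha(c_1x_1^4+c_2x_2^4-n)/p^4\big),
\]
the sum being over $1\le x_1,x_2\le P$ satisfying \eqref{eq:cong} and $p\nmid x_1x_2$. For measurable $\mathfrak B\subseteq\mathbb R/\mathbb Z$, define
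\[
\rho(n;\mathfrak B)=\sum_{p\in\mathcal M_0}\int_{\mathfrak B}G_p(\alpha)\prod_{i=3}^{11}h(c_i\alpha)\dd\alpha .
\]
By orthogonality, $\rho(n;\mathbb R/\mathbb Z)$ counts certain solutions in natural numbers of
\[
c_1x_1^4+c_2x_2^4+c_3(py_3)^4+\dots+c_{11}(py_{11})^4=n .
\]
It therefore suffices to show that it is positive. The \emph{major arcs} $\mathfrak P$ are the disjoint intervals $|\alpha-a/q|\le LQ^{-4}$ with $1\le a\le q\le L$ and $(a,q)=1$. Their complement is the set of \emph{minor arcs} $\mathfrak p$.

\section{Major arc estimate}

Write
\begin{gather*}
S(q,a)=\sum_{r=1}^qe(ar^4/q),\qquad w(\beta)=\int_0^Pe(\beta x^4)\dd x,\\
v(\beta)=\sum_{d\in\mathcal A_{I_0}}\int_0^{X/2}e(\beta d^4t^4)\dd t .
\end{gather*}
Then $v(0)\gg Q^{1-\eps}$, and integration by parts gives
\begin{equation}\label{eq:decay}
w(\beta)\ll P(1+P^4|\beta|)^{-1/4},\qquad v(\beta)\ll Q(1+Q^4|\beta|)^{-1/4}.
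\end{equation}
Let $\alpha=a/q+\beta$ lie in one of the major arcs. Each $d\in\mathcal A_{I_0}$ is coprime to $q$, so $S(q,c_iad^4)=S(q,c_ia)$. Sorting $t$ into classes modulo $q$ and applying partial summation, we obtain
\[
h(c_i\alpha)=q^{-1}S(q,c_ia)v(c_i\beta)+O(QL^2X^{-1}).
\]
In $G_p(\alpha)$ we sort $x_1$ and $x_2$ into classes modulo $p^4q$. The sum of $e(c_i\beta x^4/p^4)$ over one class is $(p^4q)^{-1}w(c_i\beta/p^4)+O(L)$. Define $b$ by $bp^4\equiv a\pmod q$, and note that $S(q,c_ia)=S(q,c_ib)$. The Chinese remainder theorem yields
\[
G_p(\alpha)=\frac{\varrho_p}{p^8}\,e\Big(-\frac{bn}q-\frac{\beta n}{p^4}\Big)\prod_{i=1}^2\frac{S(q,c_ib)}{q}\,w\Big(\frac{c_i\beta}{p^4}\Big)+O(\varrho_pHL^2).
\]
The measure of $\mathfrak P$ is $O(L^3Q^{-4})$, and $\varrho_pH^2\asymp HP$. The contribution of $p$ to $\rho(n;\mathfrak P)$ is consequently
\begin{equation}\label{eq:majp}
\varrho_pp^{-8}\,\mathfrak S(n;L)\,\mathfrak J_p(L)+O(HPQ^5X^{-1/2}),
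\end{equation}
where
\begin{align*}
\mathfrak S(n;L)&=\sum_{q\le L}\ \sum_{\substack{b=1\\(b,q)=1}}^q e(-bn/q)\prod_{i=1}^{11}q^{-1}S(q,c_ib),\\
\mathfrak J_p(L)&=\int_{|\beta|\le LQ^{-4}}w(c_1\beta/p^4)w(c_2\beta/p^4)\prod_{i=3}^{11}v(c_i\beta)\,e(-\beta n/p^4)\dd\beta .
\end{align*}

By Theorem 4.2 of \cite{V97}, we have $S(q,c_ib)\ll q^{3/4}$. Hence $\mathfrak S(n;L)$ differs by $O(L^{-3/4})$ from the complete singular series. This is the product of the $\varpi$-adic densities of \eqref{eq:main}, each of which is $1+O(\varpi^{-7/4})$. At a primitive $\varpi$-adic solution some partial derivative has valuation at most that of $4c_1\cdots c_{11}$. By Hensel's lemma, each density therefore has a positive lower bound independent of the admissible integer $n$. Thus $\mathfrak S(n;L)\gg1$.

By \eqref{eq:decay}, extending $\mathfrak J_p(L)$ to the whole line introduces an error $O(P^2Q^5L^{-7/4})$. By Fourier inversion, the completed integral is $p^4$ times the value at $n$ of a continuous density. This density is the convolution of $\omega$ with a positive measure of mass $v(0)^9$ supported in $[-\eta P^4/2,\eta P^4/2]$. It follows from \eqref{eq:density} that $\mathfrak J_p(L)\gg p^4P^{-2}v(0)^9$. Since $P^{-2}Q^4=HP$, we may sum \eqref{eq:majp} over $p$ to reach the following conclusion.

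\begin{prop}\label{prop:major}
One has $\operatorname{Re}\rho(n;\mathfrak P)\gg P^{-\eps}HMPQ^5$.
\end{prop}

\section{Auxiliary estimates}

In this section and the next, $P$ and $M$ are free parameters with $1\le M\le P$, and we put $Q=P/M$ and $H=P/M^4$. Let $\mathcal M$ be a set of odd squarefree integers $m$ with $M\ll m\le M$. Define
\begin{equation}\label{eq:Theta}
\Theta_m(\alpha)=\sum_{\xi\bmod m^4}\Big|\sum_{\substack{1\le x\le P\\x\equiv\xi\ (m^4)}}e(\alpha x^4/m^4)\Big|^2 .
\end{equation}
On expanding the square, we find that
\begin{equation}\label{eq:ThetaPhi}
\sum_{m\in\mathcal M}\Theta_m(\alpha)\le MP+2|\Phi(\alpha)|,
\end{equation}
where
\begin{gather*}
\Phi(\alpha)=\sum_{m\in\mathcal M}\sum_{k\ge1}S_{k,m}(\alpha),\qquad
S_{k,m}(\alpha)=\sum_{1\le x\le P-km^4}e(\alpha\Psi(x,k,m)),\\
\Psi(x,k,m)=m^{-4}\big((x+km^4)^4-x^4\big).
\end{gather*}
Only values $k\le H_1$ occur, for some $H_1\asymp H$. With $z=2x+km^4$ and $y=2x+l+km^4$, one has the identities
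\begin{align}
2\Psi(x,k,m)&=kz(z^2+k^2m^8),\label{eq:id1}\\
\Psi(x+l,k,m)-\Psi(x,k,m)&=kl(3y^2+l^2+k^2m^8).\label{eq:id2}
\end{align}
The first lemma is of a kind familiar from \cite{V89}.

\begin{lem}\label{lem:Phimom}
One has
\[
\int_0^1\Big|\frac{\Phi(\alpha)}{MP}\Big|^2\dd\alpha\ll P^\eps M^{-5},\qquad
\int_0^1\Big|\frac{\Phi(\alpha)}{MP}\Big|^4\dd\alpha\ll P^{1+\eps}M^{-13}.
\]
\end{lem}

\begin{proof}
We may suppose that $H_1\ge1$. By \eqref{eq:id1}, the value of $\Psi$ determines $k$ and $z$, and hence $m$, in $O(P^\eps)$ ways. So $\int_0^1|\Phi|^2\ll P^\eps HMP$, which is the first bound.

By Cauchy's inequality, $\int_0^1|\Phi|^4$ is $O(HM)$ times the number of solutions of
\[
\Psi(x_1,k,m)-\Psi(x_2,k,m)=\Psi(x_3,k_3,m_3)-\Psi(x_4,k_4,m_4).
\]
Those with $x_1=x_2$ number $O(P^\eps(HMP)^2)$, by the first bound. For the others, fix the variables on the right. By \eqref{eq:id2} there are $O(P^\eps)$ choices for $k$ and $l=x_1-x_2$. These fix $3y^2+(km^4)^2$, leaving $O(P^\eps)$ choices for $y$ and $m$. Hence $\int_0^1|\Phi|^4\ll P^{2+\eps}H^3M^3$, as required.
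\end{proof}

Define the \emph{height} of $\alpha$ by
\[
\hgt(\alpha)=\min_{q\in\mathbb N,\ a\in\mathbb Z}\big(q+Q^4|q\alpha-a|\big).
\]
Dirichlet's theorem gives $\hgt(\alpha)\le2Q^2$. For a fixed non-zero integer $c$, we have $\hgt(c\alpha)\asymp\hgt(\alpha)$. Note also that
\[
Q^4=HP^3=PH^3M^8 .
\]

\begin{lem}\label{lem:baker}
If $P^{9/50}\le M\le P^{1/5}$, then
\[
\Phi(\alpha)\ll P^\eps HMP\big(\hgt(\alpha)^{-1/3}+P^{-1/4}\big).
\]
\end{lem}

\begin{proof}
We use the cubic case of Theorem 5.1 of Baker \cite{Baker}. Let $\phi$ be a real cubic polynomial with leading coefficient $\alpha_3$, let $N$ be large, and suppose that $|\sum_{x\le N}e(\phi(x))|\ge A\ge N^{3/4+\eps}$. Then some natural number $r\le N^\eps(N/A)^3$ satisfies $\|r\alpha_3\|\le N^\eps A^{-3}$.

Let $q$ and $a$ attain the minimum defining $\hgt(\alpha)$, so that $(a,q)=1$, and put $\beta=\alpha-a/q$. Suppose that $|S_{k,m}(\alpha)|=P/U$ with $U\le P^{1/4-\eps}$. The leading coefficient of $\Psi$ is $4k$, so there are integers $r\ge1$ and $b$ with
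\[
r+P^3|4kr\alpha-b|\ll P^\eps U^3\le P^{3/4}.
\]
Then $|4kra-bq|\ll Q^2P^{-9/4}+HP^{3/4}Q^{-2}=o(1)$. Thus $b/(4kr)=a/q$, and in particular $r\ge q/(q,4k)$. It follows that
\[
P^\eps U^3\gg r(1+kP^3|\beta|)\gg\frac{k\hgt(\alpha)}{(q,k)H}.
\]
Since $\sum_{k\le H_1}((q,k)H/k)^{1/3}\ll q^\eps H$, the lemma follows on summing over $k$ and $m$.
\end{proof}

For large heights we need to exploit the sum over $m$. Put $W=P^{3/25}$. When $M=P^{9/50}$, we have $H=P^{7/25}$, and so
\begin{equation}\label{eq:W}
H^3W=P^{24/25},\qquad M^8W^3=P^{24/25}H^3,\qquad W<M .
\end{equation}

\begin{lem}\label{lem:E}
Suppose that $M=P^{9/50}$ and $\hgt(\alpha)\gg W^8$. Then
\[
\sum_{k\le H_1}\ \sum_{\substack{m,m'\in\mathcal M\\m\ne m'}}\min\big\{P,\|\alpha k^3(m^8-m'^8)\|^{-1}\big\}\ll P^{1+\eps}HM^2W^{-1}.
\]
\end{lem}

\begin{proof}
Write $\Delta=m^8-m'^8$. We begin by showing that for $r\in\mathbb N$,
\begin{equation}\label{eq:pairs}
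\#\{(m,m')\in\mathcal M^2:r\mid\Delta\}\ll r^\eps(M^2r^{-1/4}+M).
\end{equation}
For such a pair, $(m,r)=(m',r)=d$, say. Since $m$ and $m'$ are squarefree, $u=m/d$ and $u'=m'/d$ are coprime to $r$. Also $u^8\equiv u'^8\pmod{r_1}$, where $r_1=r/(r,d^8)$. Each divisor $d$ of $r$ thus accounts for $\ll r^\eps(M/d)(M/(dr_1)+1)$ pairs. As $r\le(d^2r_1)^4$, this proves \eqref{eq:pairs}.

Next, for a natural number $t\ll W$, let $\mathcal D(t)$ be the set of pairs $m\ne m'$ with $\|\alpha t^3\Delta\|\le W^3P^{-1}H^{-3}$. We claim that
\begin{equation}\label{eq:Dt}
|\mathcal D(t)|\ll P^\eps M^2W^{-1}.
\end{equation}
Suppose that $|\mathcal D(t)|>P^\eps M^2W^{-1}$ with $P$ large. Let $a_\Delta$ be the integer nearest to $\alpha t^3\Delta$. For any two pairs in $\mathcal D(t)$, we see from \eqref{eq:W} that
\[
|a_\Delta\Delta'-a_{\Delta'}\Delta|\le2M^8W^3P^{-1}H^{-3}<1 .
\]
So all the $a_\Delta/\Delta$ equal one reduced fraction $a/r$. Then $r\le M^8$ and $r$ divides each $\Delta$, whence \eqref{eq:pairs} gives $r\ll W^4P^{-\eps}$. Moreover, some pair in $\mathcal D(t)$ has $|m-m'|\gg M/W$, and for this pair $|\Delta|\gg M^8/W$. Therefore
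\[
\hgt(\alpha)\le t^3r+Q^4r\,\|\alpha t^3\Delta\|/|\Delta|\ll rW^4\ll W^8P^{-\eps}.
\]
This contradicts our hypothesis, and \eqref{eq:Dt} follows.

For $1\le w\le W$, let $N(m,m')$ be the number of $k\le H_1$ with $\|\alpha k^3\Delta\|\le w/P$. By dyadic subdivision, the lemma will follow once we show that
\begin{equation}\label{eq:Nw}
\sum_{m\ne m'}N(m,m')\ll P^\eps wHM^2W^{-1}.
\end{equation}
The pairs with $N(m,m')\le wH/W$ contribute acceptably. Consider a pair with $U<N(m,m')\le2U$, where $U\ge wH/W$. For each $k$ counted, let $b_k$ be the integer nearest to $\alpha k^3\Delta$. Since $2H_1^3w/P<1$ by \eqref{eq:W}, all the $b_k/k^3$ equal one reduced fraction $b/r$. Let $t$ be the least natural number with $r\mid t^3$. Every $k$ counted is a multiple of $t$, so the largest such $k$ exceeds $Ut$. Hence $t\le H_1/U\ll W$, and with this largest $k$ we have
\[
\|\alpha t^3\Delta\|\le(t/k)^3|\alpha k^3\Delta-b_k|\le wP^{-1}U^{-3}\le W^3P^{-1}H^{-3}.
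\]
Our pair thus lies in $\mathcal D(t)$ for some $t\le H_1/U$. By \eqref{eq:Dt}, such pairs contribute $\ll U(H/U)P^\eps M^2/W$ to \eqref{eq:Nw}. It remains to sum over dyadic values of $U$.
\end{proof}

\begin{lem}\label{lem:flat}
Suppose that $M=P^{9/50}$ and $\hgt(\alpha)\gg P^{24/25}$. Then
\[
\Phi(\alpha)\ll P^{1+\eps}M\big(1+P/\hgt(\alpha)\big)^{1/4}.
\]
\end{lem}

\begin{proof}
By Cauchy's inequality and \eqref{eq:id2}, we have
\begin{equation}\label{eq:F}
|\Phi(\alpha)|^2\ll HM(HMP+|F|),\qquad F=\sum_{m,k,l,y}e\big(\alpha kl(3y^2+l^2+k^2m^8)\big).
\end{equation}
The sum is over $m\in\mathcal M$ and natural numbers $k\le H_1$, $l\le P$ and $y\le2P$ with $y\equiv k+l\pmod2$, subject to the condition that both of $y\pm(l+km^4)$ lie in $[1,2P]$. We detect this last condition by two integrations against $\sum_{1\le u\le2P}e(-\beta u)$, whose $L^1$ norm is $O(\log P)$. Another use of Cauchy's inequality shows that $F\ll P^\eps(DE)^{1/2}$, where for some real $\beta_1$ and $\beta_2$,
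\[
D=\sum_{k,l}\Big|\sum_{\substack{y\le2P\\y\equiv k+l\ (2)}}e(3\alpha kly^2+\beta_1y)\Big|^2,\quad
E=\sum_{k,l}\Big|\sum_{m\in\mathcal M}e(\alpha lk^3m^8+\beta_2km^4)\Big|^2 .
\]
On expanding $E$ and summing over $l$, we infer from Lemma \ref{lem:E} and \eqref{eq:W} that $E\ll P^{1+\eps}HM^2/W$.

Weyl differencing and the divisor bound give
\[
D\ll HP^2+P^\eps\sum_{1\le u\le N}\min\{P,\|\alpha u\|^{-1}\},
\]
with $N\asymp HP^2$. Choose coprime $a$ and $q\le2N$ with $|q\alpha-a|\le1/(2N)$. If $q\nmid u$ then $\|\alpha u\|\ge\frac12\|au/q\|$, and these terms contribute $O(N\log N)$. The multiples of $q$ contribute
\[
\ll\min\{NP/q,\ |q\alpha-a|^{-1}\log N\}\ll NP(\log N)/\hgt(\alpha),
\]
because $NP\asymp Q^4$. Hence $D\ll P^\eps HP^2(1+P/\hgt(\alpha))$. We substitute these bounds into \eqref{eq:F}, and note that $H^2P^{3/2}W^{-1/2}=P^2$ and $H^2\le P$.
\end{proof}

Lemmata \ref{lem:baker} and \ref{lem:flat} combine to give the next statement.

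\begin{cor}\label{cor:B}
Suppose that $M=P^{9/50}$ and $\hgt(\alpha)\asymp Y$. Then
\[
MP+|\Phi(\alpha)|\ll P^\eps HMP\,B(Y),
\]
where
\[
B(Y)=\begin{cases}
Y^{-1/3},&\text{when }Y\le P^{3/4},\\
P^{-1/4},&\text{when }P^{3/4}<Y\le P^{24/25},\\
P^{-3/100}Y^{-1/4},&\text{when }P^{24/25}<Y\le P,\\
P^{-7/25},&\text{when }Y>P.
\end{cases}
\]
\end{cor}

Our last auxiliary estimate is used for pruning. Let $g(\alpha)$ be the sum of $e(\alpha y^4)$ over any set of integers in $[1,Q]$, and put
\begin{equation}\label{eq:Lambda}
\Lambda_\sigma(Y)=Q^{4-\sigma}\int_{\hgt(\alpha)\le Y}|g(\alpha)|^\sigma\dd\alpha,\qquad
\Lambda_\sigma=Q^{4-\sigma}\int_0^1|g(\alpha)|^\sigma\dd\alpha .
\end{equation}

\begin{lem}\label{lem:prune}
If $2\le\sigma\le\tau$, $\tau>2$ and $\vartheta=(\tau-\sigma)/(\tau-2)$, then for $Y\ge1$,
\[
\Lambda_\sigma(Y)\ll Q^\eps\big(Y+Y^2/Q\big)^{\vartheta}\Lambda_\tau^{1-\vartheta}.
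\]
\end{lem}

\begin{proof}
Let $\nu(q)$ be the number of $1\le y,y'\le Q$ with $q\mid y^4-y'^4$. By orthogonality, $\sum_{a=1}^q|g(a/q+\beta)|^2\le q\nu(q)$. Integrate over $|\beta|\le Y/(qQ^4)$, and sum over $q\le Y$. The divisor bound gives $\sum_{q\le Y}\nu(q)\ll YQ+Q^{2+\eps}$, so that $\Lambda_2(Y)\ll Q^\eps(Y+Y^2/Q)$. Now apply H\"older's inequality.
\end{proof}

\section{Mean value estimates}

Write $U_\sigma(I)=\int_0^1|h_I(\alpha)|^\sigma\dd\alpha$. Let $\mathfrak E_I$ be the set of $\alpha\in[0,1)$ for which
\[
|h_I(\alpha)|\le2^{J+1}|h_{I\setminus T}(d^4\alpha)|
\]
for some non-empty $T\subseteq I$ and some $d\in\mathcal A_T$. Let $\mathfrak F_I$ be its complement. By a change of variables,
\begin{equation}\label{eq:exc}
\int_{\mathfrak E_I}|h_I(\alpha)|^\sigma\dd\alpha\ll\sum_{\emptyset\ne T\subseteq I}X^{|T|}U_\sigma(I\setminus T).
\end{equation}
Suppose that $\lambda\ge1$, and that $U_\sigma(I')\ll Z_{I'}^\lambda X^{C}$ for all proper subsets $I'$ of $I$. Then the right hand side of \eqref{eq:exc} is $O(Z_I^\lambda X^C)$, with the same $C$. When we prove such a bound by induction on $|I|$, we therefore need only consider $\mathfrak F_I$.

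\begin{lem}\label{lem:fibre}
Let $T\subseteq I$, $M=X^{|T|}$, $\mathcal M=\mathcal A_T$ and $P\ge Z_I$. There is a subsum $\Phi_1$ of $\Phi$ such that, for every non-negative measurable $F$ of period $1$,
\begin{equation}\label{eq:fibre}
\sum_{m\in\mathcal M}\int_{\mathfrak F_I}|h_I(\alpha)|^2F(m^4\alpha)\dd\alpha\ll\int_0^1\big(MP+|\Phi_1(\alpha)|\big)F(\alpha)\dd\alpha .
\end{equation}
Moreover, when $\sigma\ge4$ is an even integer,
\begin{equation}\label{eq:even}
\int_{\mathfrak F_I}|h_I(\alpha)|^\sigma\dd\alpha\ll M^{\sigma-3}\int_0^1\big(MP+|\Phi(\alpha)|\big)|h_{I\setminus T}(\alpha)|^{\sigma-2}\dd\alpha .
\end{equation}
\end{lem}

\begin{proof}
Let $h^{(m)}$ be the part of $h_I$ in which the variable is coprime to $m$. By inclusion-exclusion, $h_I(\alpha)-h^{(m)}(\alpha)$ is a signed sum of fewer than $2^J$ terms $h_{I\setminus T'}(d^4\alpha)$ with $T'\ne\emptyset$ and $d\in\mathcal A_{T'}$. Hence $|h_I|\le2|h^{(m)}|$ on $\mathfrak F_I$. Next,
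\[
\int_0^1|h^{(m)}(\alpha)|^2F(m^4\alpha)\dd\alpha=\int_0^1F(\gamma)\,m^{-4}\sum_{j\bmod m^4}\Big|h^{(m)}\Big(\frac{\gamma+j}{m^4}\Big)\Big|^2\dd\gamma .
\]
By orthogonality, the average over $j$ is
\[
\sum_{b\bmod m^4}\Big|\sum_{x^4\equiv b\ (m^4)}e(\gamma x^4/m^4)\Big|^2,
\]
where $x$ runs over the integers occurring in $h^{(m)}$. A reduced residue modulo $m^4$ has at most $4^J$ fourth roots. By Cauchy's inequality, the last expression is therefore $O(\Theta_m^*(\gamma))$, where $\Theta^*_m$ is \eqref{eq:Theta} with the same restriction on $x$. Expanding as in \eqref{eq:ThetaPhi}, we obtain \eqref{eq:fibre}.

For \eqref{eq:even}, we deduce from \eqref{eq:factor} and H\"older's inequality that
\[
|h_I(\alpha)|^{\sigma-2}\le M^{\sigma-3}\sum_{m\in\mathcal M}|h_{I\setminus T}(m^4\alpha)|^{\sigma-2},
\]
and take $F=|h_{I\setminus T}|^{\sigma-2}$ above. The integral of $\Theta_m^*F$ then counts solutions of an equation, and so does not decrease when $\Theta_m^*$ is replaced by $\Theta_m$. Now apply \eqref{eq:ThetaPhi}.
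\end{proof}

We call a pair $(s,\delta)$, with $s\ge1$ and $0\le\delta\le1$, \emph{permissible} if there is a constant $C$, independent of $J$, such that
\[
U_{2s}(I)\ll Z_I^{s+\delta}X^C\qquad\text{for all }I .
\]
By H\"older's inequality, permissible pairs form a convex set, and one may decrease $s$ or increase $\delta$. The pair $(1,0)$ is permissible by orthogonality.

\begin{lem}\label{lem:step}
If $(s,0)$ is permissible, then so is $\big(1+5s/(5+s),0\big)$. If $(s,\delta)$ is permissible, then so is
\begin{equation}\label{eq:map}
\Big(1+\frac{13s}{13+s-\delta},\ \frac{s+12\delta}{13+s-\delta}\Big).
\end{equation}
\end{lem}

\begin{proof}
In the first case put $(t,a,b)=(2,5,0)$ and $\delta=0$. In the second put $(t,a,b)=(4,13,1)$. With $D=a+s-\delta$, the new pair is
\[
s'=1+as/D,\qquad\delta'=b-a(b-\delta)/D .
\]
Write $Z=Z_I$. As explained after \eqref{eq:exc}, it suffices to bound the integral of $|h_I|^{2s'}$ over $\mathfrak F_I$. The points with $|h_I|^2\le Z$ contribute at most $Z^{s'}$. For $K=Z^x$ with $0\le x\le1$, let $\mathfrak K$ be the set of $\alpha\in\mathfrak F_I$ with $KZ<|h_I(\alpha)|^2\le2KZ$, and let $\mu$ be its measure.

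We choose the factor to be removed in terms of $K$. Put
\[
\theta=(sx+b-\delta)/D,
\]
so that $0\le\theta<1$. Take $T\subseteq I$ with $|T|=\lfloor\theta(|I|+1)\rfloor$, and put $M=X^{|T|}$. Then $Z^\theta/X<M\le Z^\theta$.

Put $V=(KZ)^{1/2}/(2M)$. Define $\psi(\gamma)$ to be $|h_{I\setminus T}(\gamma)|/V$ when this exceeds $1$, and to be $0$ otherwise. By hypothesis, and by the choice of $\theta$,
\begin{equation}\label{eq:nu}
\int_0^1\psi(\gamma)^{2s}\dd\gamma\ll(K/M)^{-s}(Z/M)^\delta X^C\le Z^{b-a\theta}X^C .
\end{equation}
When $\alpha\in\mathfrak K$, the sum \eqref{eq:factor} exceeds $2MV$ in modulus, and its terms of modulus at most $V$ contribute at most $MV$. So $\sum_m\psi(m^4\alpha)\ge M$. Let $\sigma=2s(1-1/t)$, so that $1\le\sigma\le2s$. Since $\psi$ takes no values in $(0,1)$, we have $\psi\le\psi^\sigma\le\psi^{2s}$. Applying \eqref{eq:fibre} with $P=Z$ and $F=\psi^\sigma$, and then H\"older's inequality, we obtain
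\[
\mu K\ll\int_0^1\psi^{2s}\dd\gamma+\Big(\int_0^1\Big|\frac{\Phi_1}{MZ}\Big|^t\dd\gamma\Big)^{1/t}\Big(\int_0^1\psi^{2s}\dd\gamma\Big)^{1-1/t}.
\]
As $t$ is even, the $t$th moment of $\Phi_1$ is at most that of $\Phi$. By Lemma \ref{lem:Phimom}, the integral involving $\Phi_1$ is therefore $O(Z^{b+\eps}M^{-a})$, which is $O(Z^{b-a\theta}X^{14})$. Together with \eqref{eq:nu}, this gives
\[
\mu\ll K^{-1}Z^{b-a\theta}X^{C+14}=K^{-s'}Z^{\delta'}X^{C+14}.
\]
Thus $\mathfrak K$ contributes $O(Z^{s'+\delta'}X^{C+14})$. Summing over the $O(\log X)$ dyadic values of $K$ completes the proof.
\end{proof}

\begin{prop}\label{prop:8}
For every $I$ one has $U_8(I)\ll Z_I^{4.525}X^C$.
\end{prop}

\begin{proof}
Starting from $s=1$, the iterates of $s\mapsto1+5s/(5+s)$ increase to $(1+\sqrt{21})/2>2.79$. Hence $(2.79,0)$ is permissible. We apply \eqref{eq:map} four times, at each stage rounding $s$ down and $\delta$ up. This gives in turn the permissible pairs
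\[
(3.2970,\,0.1767),\quad(3.6588,\,0.3361),\quad(3.9139,\,0.4713),\quad(4.0944,\,0.5820).
\]
The segment joining the last two meets the line $s=4$ at a point with $\delta<0.5242$.
\end{proof}

\begin{prop}\label{prop:10}
For every $I$ one has $U_{10}(I)\ll Z_I^{6.1505}X^{C}$.
\end{prop}

\begin{proof}
Let $C_0\ge0$ be the constant of Proposition \ref{prop:8}. We prove the bound by induction on $|I|$, with $C_1=4(C_0+40)$ in place of $C$. It is trivial when $I$ is empty. Otherwise, take $T\subseteq I$ with $|T|=\lceil9(|I|+1)/50\rceil$. Put $M=X^{|T|}$ and $P=M^{50/9}$, so that $Z_I\le P\le Z_IX^6$.

Use the notation \eqref{eq:Lambda} with $g=h_{I\setminus T}$. Then $\Lambda_8\ll Q^{0.525}X^{C_0}$, and by induction $\Lambda_{10}\ll Q^{0.1505}X^{C_1}$. Observe that $B(Y)\le Y^{-1/4}$ for $1\le Y\le P$, and that $M^7\cdot HMP\cdot Q^4=P^6$. Hence \eqref{eq:even}, Corollary \ref{cor:B} and a dyadic dissection by height give
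\[
\int_{\mathfrak F_I}|h_I|^{10}\dd\alpha\ll P^{6+\eps}\Big(P^{-0.28}\Lambda_8+\max_{1\le Y\le P}Y^{-1/4}\Lambda_8(Y)\Big).
\]
Since $Q=P^{0.82}$, the first term in parentheses is $O(P^{0.1505}X^{C_0})$. By Lemma \ref{lem:prune}, the second is
\[
\ll P^\eps M^{1/4}\Lambda_{10}^{3/4}\ll P^{0.138}X^{3C_1/4}.
\]
The integral is therefore $O\big(Z_I^{6.1505}X^{38}(X^{C_0}+X^{3C_1/4})\big)$. In view of \eqref{eq:exc}, this completes the induction.
\end{proof}

For pruning we need a twelfth moment in which the loss is only a small power of $X$.

\begin{prop}\label{prop:12}
If $|I|$ exceeds a certain constant independent of $J$, then $U_{12}(I)\ll Z_I^8X^{1/1000}$.
\end{prop}

\begin{proof}
Let $\lambda_j$ be the infimum of those $\lambda\ge0$ for which $U_{12}(I)\ll Z_I^8X^\lambda$ whenever $|I|=j-1$. Trivially $\lambda_j\le4j$. Let $j_0\ge50$ be a large constant, independent of $J$, and suppose that $|I|+1=j>j_0$. Take $T\subseteq I$ with $|T|=\lceil9j/50\rceil$, and put $M=X^{|T|}$, $P=Z_I$ and $g=h_{I\setminus T}$. Then $P^{9/50}\le M\le P^{1/5}$, so that $H\ge P^{1/5}$ and $Q>P^{3/4}$. By \eqref{eq:even} and Lemma \ref{lem:baker},
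\[
\int_{\mathfrak F_I}|h_I|^{12}\dd\alpha\ll P^{8+\eps}\Big(P^{-1/5}\Lambda_{10}+\max_{1\le Y\le P^{3/4}}Y^{-1/3}\Lambda_{10}(Y)\Big).
\]
The first term in parentheses is $O(1)$, by Proposition \ref{prop:10} and the choice of $j_0$. The second is $O(P^\eps\Lambda_{12}^{4/5})$, by Lemma \ref{lem:prune}. With $j'=j-|T|\ge j/2$, we conclude from \eqref{eq:exc} that
\[
\lambda_j\le\max\Big\{\tfrac45\lambda_{j'},\ \max_{1\le i<j}(\lambda_{j-i}-7i)\Big\}\qquad(j>j_0).
\]
Induction shows first that $\lambda_j\le4j_0$ for all $j$. The terms with $i\ge j_0$ may therefore be discarded. Consequently, if $\lambda_j\le A$ for all $j\ge j_1$, then $\lambda_j\le\max\{4A/5,A-7\}$ for all $j>2j_1+j_0$. A number of repetitions depending only on $j_0$ brings the bound below $1/1000$.
\end{proof}

\section{Minor arc estimate}

We return to the parameters \eqref{eq:param}, and take $\mathcal M=\mathcal M_0$ and $g=h$. In a reduced solution of \eqref{eq:cong}, either residue determines the other in at most four ways. Sorting $x_1$ and $x_2$ into classes modulo $p^4$, we thus obtain
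\[
|G_p(\alpha)|\le2\Theta_p(c_1\alpha)+2\Theta_p(c_2\alpha).
\]
The heights of $\alpha,c_1\alpha,\dots,c_{11}\alpha$ are all of the same order. Hence, by \eqref{eq:ThetaPhi} and Corollary \ref{cor:B},
\[
\sum_{p\in\mathcal M_0}|G_p(\alpha)|\ll P^\eps HMP\,B(\hgt(c_i\alpha))\qquad(3\le i\le11).
\]
Also $\hgt(\alpha)>L$ on $\mathfrak p$. We bound $\prod_i|h(c_i\alpha)|$ by $\sum_i|h(c_i\alpha)|^9$, and substitute $\gamma=c_i\alpha$ in the $i$th term. This gives
\begin{equation}\label{eq:minor}
\rho(n;\mathfrak p)\ll P^\eps HMPQ^5\,\Xi,\qquad
\Xi=Q^{-5}\int_{\hgt(\gamma)\gg L}B(\hgt(\gamma))|h(\gamma)|^9\dd\gamma .
\end{equation}
Since $Q=P^{0.82}$, Propositions \ref{prop:8}, \ref{prop:10} and \ref{prop:12} show that
\[
\Lambda_8\ll P^{0.4305}X^C,\qquad\Lambda_{10}\ll P^{0.12341}X^C,\qquad\Lambda_{12}\ll X^{1/1000}.
\]
We split $\Xi$ into four parts according to the height.

First consider heights exceeding $P$. By Schwarz's inequality,
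\[
\Lambda_9\le(\Lambda_8\Lambda_{10})^{1/2}\ll P^{0.277}X^C .
\]
Here $B=P^{-0.28}$, so this part of $\Xi$ is $O(P^{-0.003}X^C)$.

For $Q\le Y\le P$, Lemma \ref{lem:prune} with $\tau=10$ gives
\begin{equation}\label{eq:nine}
\Lambda_9(Y)\ll P^\eps(Y^2/Q)^{1/8}\Lambda_{10}^{7/8}\ll(Y^2/Q)^{1/8}P^{0.108}X^C .
\end{equation}
For heights in $(P^{24/25},P]$ we have $B\le P^{-0.27}$. By \eqref{eq:nine} with $Y=P$, their contribution is
\[
\ll P^{-0.27+0.1475+0.108}X^C=P^{-0.0145}X^C .
\]
For heights in $(P^{3/4},P^{24/25}]$ we have $B=P^{-0.25}$. By \eqref{eq:nine} with $Y=P^{24/25}$, their contribution is
\[
\ll P^{-0.25+0.1375+0.108}X^C=P^{-0.0045}X^C .
\]

Finally, consider heights in $(Y/2,Y]$, where $L\ll Y\le P^{3/4}$. Now $Y<Q$, and Lemma \ref{lem:prune} with $\tau=12$ bounds their contribution by
\[
\ll P^\eps Y^{-1/3}Y^{3/10}\Lambda_{12}^{7/10}\ll P^\eps Y^{-1/30}X^{7/10000}.
\]
Summing dyadically and recalling that $L=X^{1/10}$, we find that this part is $O(X^{-1/400})$.

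Since $P=X^J$ and $C$ does not depend on $J$, the first three parts are $O(X^{-1})$ once $J$ is large enough. Thus $\Xi\ll X^{-1/400}$, and \eqref{eq:minor} yields the following.

\begin{prop}\label{prop:minor}
One has $\rho(n;\mathfrak p)\ll HMPQ^5X^{-1/500}$.
\end{prop}

By Propositions \ref{prop:major} and \ref{prop:minor}, the count $\rho(n;\mathbb R/\mathbb Z)$ is positive when $P$ is large. This proves Theorem \ref{thm:diag}, and with it Theorem \ref{thm:waring}.

\end{document}
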